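\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\ex}{\mathbf{ex}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Bt}{\widetilde{B}}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\Fract}{Fract}

\begin{document}
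\title[Cluster structures and classification of CGL extensions]
{From quantum Ore extensions to quantum cluster algebras:
structure and classification of all CGL extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goodearl and Yakimov placed each CGL extension between a quantum affine
space algebra and a quantum torus, both built from prime elements. We prove
that these elements always form a seed whose quantum cluster algebra and
upper quantum cluster algebra are equal to the given CGL extension. No
symmetry condition and no condition on the scalars is needed. The proof
determines all possible skew derivations and leads to a classification of
CGL extensions of every length by explicit combinatorial data. We also show
that Cauchon's quantum torus is always the torus of a seed, and we prove
the cluster and classification theorems for all Poisson CGL extensions.
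\end{abstract}
\maketitle

\section{Introduction}

Consider an iterated skew polynomial algebra over an infinite field $\KK$,
\begin{equation}\label{Ore}
R=\KK[x_1][x_2;\sig_2,\de_2]\cdots[x_N;\sig_N,\de_N],
\end{equation}
and let $R_k$ be the subalgebra generated by $x_1,\dots,x_k$. Following
\cite{LLR}, one calls $R$ a \emph{CGL extension} if a $\KK$-torus $\HH$ acts
rationally on $R$ by algebra automorphisms in such a way that:
\begin{enumerate}
\item[(i)] each $x_k$ is an $\HH$-eigenvector;
\item[(ii)] each $\de_k$ is locally nilpotent;
\item[(iii)] for each $k$, some $h_k\in\HH$ acts on $R_{k-1}$ as $\sig_k$
and multiplies $x_k$ by a scalar $\la_k$ which is not a root of unity.
\end{enumerate}
We write $\sig_k(x_j)=\la_{kj}x_j$ for $j<k$, and $\de_1=0$.

The main theorem of Goodearl and Yakimov in \cite{GY1} describes the
homogeneous prime elements of all the algebras $R_k$. Up to scalars there
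are $N$ of them, $y_1,\dots,y_N$, and they are given by
\begin{equation}\label{y}
y_k=x_k\ \text{ if }\de_k=0,\qquad
y_k=y_{p(k)}x_k-c_k\ \text{ if }\de_k\ne0 .
\end{equation}
Here $c_k\in R_{k-1}$, and $p$ is the predecessor function for the level
sets of a function $\eta$ on $[1,N]$. We denote the successor function by
$s$. The $y_k$ generate a quantum affine space algebra $\calA$, and
$\calA\subseteq R\subset\TT$ for the corresponding quantum torus $\TT$.

These embeddings were designed as the first step toward a quantum cluster
algebra structure on $R$. In \cite[Theorem 8.2]{GY2}, Goodearl and Yakimov
obtained such a structure under three further hypotheses. The first is that
$R$ is \emph{symmetric}, that is, it is also a CGL extension when its
generators are adjoined in the reverse order. The other two are:
\begin{enumerate}
\item[(A)] the $\la_{kj}$ have square roots in $\KK$ which generate a group
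with no element of order $2$;
\item[(B)] the scalars $\la_k$ with $\de_k\neq0$ have a common positive
power.
\end{enumerate}
Our first theorem holds in the full generality of \cite{GY1}.

\begin{theorem}\label{tA}
For every CGL extension $R$ there is a quantum seed $\Sigma$ with cluster
$(y_1,\dots,y_N)$ and exchangeable set $\{j\mid s(j)\ne+\infty\}$ such that
\[
R=\calA(\Sigma)=\UU(\Sigma),
\]
where $\calA(\Sigma)$ and $\UU(\Sigma)$ are the quantum cluster algebra and
the upper quantum cluster algebra, with no frozen variables inverted. Up to
scalars, each $x_k$ is a cluster variable and each $c_k$ is a cluster
monomial. The exchange matrix of $\Sigma$ is given by \eqref{matrix}.
\end{theorem}

To cover arbitrary scalars, we define seeds without square roots, and the
two terms of an exchange relation then carry scalar coefficients
(Definition \ref{dseed}). If (A) holds, a rescaling turns our seeds into
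quantum seeds in the exact sense of \cite{GY2}, which includes that of
Berenstein and Zelevinsky \cite{BZ}; see Proposition \ref{pframe}. Such a
rescaling does not exist in general (Example \ref{esign}).

No classification of CGL extensions has been available outside very low
dimensions, even in the symmetric case; see \cite[\S1.2]{GY2} and
\cite[\S1.2]{Y}. We attach to $R$ a \emph{datum} consisting of the level
sets of $\eta$, the scalars $\la_k$ with $\de_k\ne0$, the multiplicities
with which the homogeneous primes of $R_{k-1}$ divide $c_k$, and the scalars
$\la_{kj}$ with $\de_j=\de_k=0$. An abstract datum is \emph{admissible} if
the matrix \eqref{matrix} built from it is integral and satisfies the
compatibility relation \eqref{compat}. Subsection \ref{sdata} has the
details.

\begin{theorem}\label{tB}
Assume that $\KK^*$ is not a torsion group. Taking data gives a bijection
from the CGL extensions of length $N$, up to rescaling of their generators,
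onto the admissible data of length $N$.
\end{theorem}

The assumption only excludes the fields over which there are no CGL
extensions of positive length. The theorem classifies presentations
\eqref{Ore}, and one algebra may have several of these.

A second quantum torus containing $R$ comes from Cauchon's method of
deleting derivations \cite{Ca}. For symmetric $R$ it is identified in
\cite[Theorem 6.6]{GY1} with the torus of prime elements of the reverse
presentation. In general there is no reverse presentation, and the
relationship is as follows.

\begin{theorem}\label{tC}
The Cauchon quantum torus of any CGL extension is the torus of a seed
mutation equivalent to $\Sigma$.
\end{theorem}

The closest earlier results without symmetry concern Poisson algebras.
Cluster structures on symmetric Poisson CGL extensions were constructed in
\cite{GY3}, and these extensions were classified by Lu and Matviichuk
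\cite{LM}. For an arbitrary Poisson CGL extension, Liu, Lu, and Mi
\cite[\S1.2]{LLM} read off an exchange matrix from the Laurent expansions of
the $c_k$. Under a rationality condition on the $\la_k$ and a normalization
of the generators, they proved that $R$ is the associated \emph{upper}
cluster algebra. Our method gives the cluster algebra as well.

\begin{theorem}\label{tD}
Over a field of characteristic $0$, every Poisson CGL extension is a cluster
algebra of geometric type, equal to its upper cluster algebra, in which all
clusters are log-canonical and the $x_k$ are scalar multiples of cluster
variables. Up to rescaling of generators, Poisson CGL extensions are
classified by the additive version of admissible data.
\end{theorem}

The proof in \cite{GY2} produces mutations by reordering the generators,
which is where symmetry enters. We keep the order fixed. Suppose that
$R_{k-1}$ is already a cluster algebra, and pass to a seed in which the row
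of the frozen variable $y_{p(k)}$ has constant sign. Such seeds were called
\emph{optimized} by Gross, Hacking, Keel, and Kontsevich \cite{GHKK}. For the
correct sign, local nilpotence forces $c_k$ to be a monomial in this seed,
and \eqref{y} becomes an exchange relation. The other main point is that
optimized seeds of both signs continue to exist for $R_k$. In the
commutative setting, Fei \cite{Fei} constructed locally nilpotent
derivations of upper cluster algebras from optimized seeds. Our $\de_k$ turn
out to be skew analogs of his derivations.

Section \ref{sseeds} sets up seeds, and Section \ref{sopt} treats optimized
indices. Section \ref{sstep} analyzes one Ore extension. Theorems \ref{tA}
and \ref{tB} are proved in Section \ref{smain}, and Theorems \ref{tC} and
\ref{tD} in Sections \ref{sCauchon} and \ref{sPoisson}.

\subsection{Notation}
We write $[a]_+=\max(a,0)$, applied to vectors coordinatewise, and $e_j$ for
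the standard basis vectors of $\Zset^N$. Signs $\ep$ are identified with
$\pm1$. The notation $a\sim b$ means $a\in\KK^*b$. In $B[x;\sig,\de]$ we
have $xb=\sig(b)x+\de(b)$.

\section{Quantum seeds with arbitrary scalars}\label{sseeds}

This section adapts the basic theory of \cite{BFZ,BZ} and
\cite[Chapter 2]{GY2}. We give proofs because those sources use square roots
of the commutation scalars. The description of mutation by automorphisms,
and by conjugation with a quantum dilogarithm, is due to Fock and Goncharov
\cite{FG}.

\subsection{Seeds and mutations}
Let $\FF$ be a division algebra over $\KK$. A \emph{cluster} in $\FF$ is a
tuple $z=(z_1,\dots,z_N)$ of nonzero elements such that $z_iz_j\sim z_jz_i$,
the elements $z^f=z_1^{f_1}\cdots z_N^{f_N}$, $f\in\Zset^N$, are linearly
independent, and their span $\TT$ has $\Fract(\TT)=\FF$. We regard the $z_j$
as defined up to scalars. A \emph{monomial} with \emph{exponent} $f$ is an
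element of $\KK^*z^f$. Let $\TT^{(k)}$ be the subalgebra generated by the
$z_j^{\pm1}$, $j\ne k$, and put $\FF^{(k)}=\Fract(\TT^{(k)})$.

\begin{definition}\label{dseed}
A \emph{quantum seed} $\Sigma$ consists of a cluster $z$, a set
$\ex\subseteq[1,N]$, and monomials $w_k$, $k\in\ex$, with exponents
$b^k=(b_{ik})_i$, such that:
\begin{enumerate}
\item[(S1)] $w_k$ commutes with $z_j$ for $j\ne k$, and
$w_kz_k=q_kz_kw_k$ for some $q_k\in\KK^*$ which is not a root of unity;
\item[(S2)] there are positive rational numbers $d_k$ with
$d_kb_{kj}=-d_jb_{jk}$ for $j,k\in\ex$.
\end{enumerate}
The \emph{exchange matrix} is $\Bt=(b_{ik})$. Indices outside $\ex$ are
\emph{frozen}.
\end{definition}

Condition (S1) implies that $b_{kk}=0$, that the $b^k$ are linearly
independent, and that
\begin{equation}\label{compat}
q_k^{b_{kj}}q_j^{b_{jk}}=1,\qquad\forall j,k\in\ex.
\end{equation}

Fix $k\in\ex$. The element $1+w_k^\ep$ is nonzero and central in
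$\FF^{(k)}$. So there is an automorphism $\phi_k^\ep$ of $\FF$ which is the
identity on $\FF^{(k)}$ and sends $z_k^{-1}$ to $z_k^{-1}(1+w_k^\ep)$. A
monomial $a$ has $z_k$-degree $m$ exactly when $w_ka=q_k^maw_k$, and then
\begin{equation}\label{phi}
\phi_k^\ep(a)=aP(w_k^\ep).
\end{equation}
Here $P$ is a rational function which depends only on $m,\ep,q_k$ and has
$P(0)=1$. It is a polynomial if $m\le0$ and the reciprocal of one if
$m\ge0$.

The \emph{mutation} $\mu_k\Sigma$ is obtained by replacing $z_k$ with
\[
z_k'=z^{-e_k+[-b^k]_+}(1+w_k)
\]
and setting
\[
w_k'=q_k^{-1}w_k^{-1},\qquad
w_j'=\phi_k^\ep(w_j)\ \text{ for }j\ne k,\ \text{ where }\ep b_{kj}\le0 .
\]
If $b_{kj}=0$, both signs give $w_j'=w_j$.

Let us check that this is a seed. For both signs,
$z_k'\sim\phi_k^\ep(z^{-e_k+[-\ep b^k]_+})$. Hence the new tuple is a
cluster with torus $\TT_k:=\phi_k^+(\TT)=\phi_k^-(\TT)$, and
$\phi_k^\ep(z^f)$ is a monomial in it with exponent
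\begin{equation}\label{E}
E_\ep f:=f-2f_ke_k+f_k[-\ep b^k]_+ .
\end{equation}
It follows that the exponents of the $w_j'$ obey the usual mutation rule
\begin{equation}\label{mut}
b_{ij}'=\begin{cases}-b_{ij},& k\in\{i,j\},\\
b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+,&\text{otherwise,}
\end{cases}
\end{equation}
which preserves (S2). If $\ep b_{kj}\le0$, then $[-\ep b_{jk}]_+=0$, so
$w_j'$ commutes with $z_k'$. The other relations in (S1) are immediate, with
the same scalars $q_j$. Finally, the automorphism $\phi_k^{-\ep}$ of the new
seed sends $z_k$ to $z_k(1+q_k^\ep w_k^\ep)$, so it is the inverse of
$\phi_k^\ep$. Therefore $\mu_k\mu_k\Sigma=\Sigma$.

A \emph{symmetry} of $\Sigma$ is an automorphism of $\FF$ which rescales
each $z_j$ and fixes each $w_k$. Symmetries commute with the $\phi_k^\pm$,
so mutation equivalent seeds have the same symmetries.

\subsection{The Laurent phenomenon}
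For frozen $v$, let $\nu_v$ be the valuation of $\FF$ given on $\TT$ by the
lowest $z_v$-degree. It is the same for $\Sigma$ and $\mu_k\Sigma$. Indeed,
choose $\ep$ with $\ep b_{vk}\ge0$. By \eqref{E}, the new valuation is
$\nu_v\circ(\phi_k^\ep)^{-1}$. If $b_{vk}=0$, then $\phi_k^\ep$ fixes $z_v$
and stabilizes $\FF^{(v)}$. Otherwise it preserves the lowest component of
each element of $\TT$, by \eqref{phi}. In both cases it preserves $\nu_v$.

Define
\[
\UU(\Sigma)=\Big\{a\in\TT\cap\bigcap_{k\in\ex}\TT_k\ \Big|\
\nu_v(a)\ge0\text{ for all frozen }v\Big\}.
\]
Both $\TT$ and $\TT_k$ are graded subalgebras of
$\bigoplus_m\FF^{(k)}z_k^m$. Comparing their components by means of
\eqref{phi} gives
\begin{equation}\label{V}
\TT\cap\TT_k=\bigoplus_{m\ge0}\TT^{(k)}z_k^m\ \oplus\
\bigoplus_{m>0}\TT^{(k)}(z_k')^m .
\end{equation}

\begin{proposition}\label{pLaurent}
For all $k\in\ex$ we have $\UU(\mu_k\Sigma)=\UU(\Sigma)$.
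\end{proposition}

\begin{proof}
Since $\mu_k$ is an involution, it suffices to show for $j\ne k$ that each
$a\in\TT\cap\TT_j\cap\TT_k$ lies in the torus of $\mu_j\mu_k\Sigma$. Choose
$\ep$ with $\ep b_{kj}\le0$, and put $\phi=\phi_k^\ep$ and $w=w_k^\ep$. The
isomorphism $\phi:\TT\to\TT_k$ preserves $z_j$-degrees by \eqref{E}, and
sends $w_j$ to $w_j'$. So the torus in question is $\phi(\TT_j)$.

Suppose that $b_{jk}\ne0$, so that $w$ has positive $z_j$-degree. Embed
$\FF$ in the skew Laurent series ring $\FF^{(j)}((z_j))$. Let $V$ be the
subring of series all of whose components lie in $\TT\cap\TT_j$. As $q_k$ is
not a root of unity, there is a series $\Psi(X)\in1+X\KK[[X]]$ with
$\Psi(q_k^{-\ep}X)=(1+X)\Psi(X)$. Conjugation by $\Psi(w)$ agrees with
$\phi$ on each $z_i$, hence on $\FF$. By \eqref{V}, $\Psi(w)^{\pm1}\in V$.
Thus
\[
\phi^{-1}(a)=\Psi(w)^{-1}a\Psi(w)\in V\cap\TT\subseteq\TT_j .
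\]

Suppose that $b_{jk}=b_{kj}=0$. Let $S$ be the quantum torus on the $z_i$,
$i\ne j,k$. It is a free module over its central subalgebra
$L=\KK[w_j^{\pm1},w_k^{\pm1}]$, which is a Laurent polynomial ring in two
variables. The algebras $\TT,\TT_j,\TT_k,\phi(\TT_j)$ are bigraded by the
degrees in $z_j$ and $z_k$. By \eqref{phi}, their components of bidegree
$(l,m)$ are $z_j^lz_k^m$ times $S$, $PS$, $QS$, $PQS$, respectively, for
some nonzero $P\in\KK(w_j)$ and $Q\in\KK(w_k)$. No prime of $L$ occurs in
both $P$ and $Q$. Hence $PL\cap QL\subseteq PQL$, and so
$PS\cap QS\subseteq PQS$.
\end{proof}

Thus $\UU(\Sigma)$ is the \emph{upper quantum cluster algebra}: it consists
of the elements which are Laurent polynomials in every cluster of the
mutation class, with nonnegative powers of the frozen variables. It contains
the \emph{quantum cluster algebra} $\calA(\Sigma)$, which is generated by
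the members of all these clusters, the \emph{cluster variables}. A
\emph{cluster monomial} is a monomial with nonnegative exponent in one of
these clusters. Note that for $a\in\UU(\Sigma)$ and frozen $v$,
\begin{equation}\label{div}
a\in z_v^m\,\UU(\Sigma)\iff\nu_v(a)\ge m .
\end{equation}

\subsection{Comparison with toric frames}
Write $z^fz^g=\Omega(f,g)z^gz^f$.

\begin{proposition}\label{pframe}
Suppose that the $b^k$ are part of a basis of $\Zset^N$, and that
$\Omega=\rho^2$ for an alternating bicharacter $\rho$ with $\rho(b^k,e_j)=1$
for all $j\ne k$. Then, after rescaling cluster variables, the seeds in the
mutation class of $\Sigma$ and the mutations between them are those of
\cite[Chapter 2]{GY2}.
\end{proposition}

\begin{proof}
Put $t_k=\rho(b^k,e_k)$, so that $t_k^2=q_k$. Choose a toric frame, that is,
monomials $M(f)$ of exponent $f$ with $M(f)M(g)=\rho(f,g)M(f+g)$. After
multiplying $M$ by a character of $\Zset^N$, we have $w_j=t_j^{-1}M(b^j)$
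for all $j\in\ex$. For either sign, the frame
$M'=\phi_k^\ep\circ M\circ E_\ep$ satisfies $M'(e_j)=M(e_j)$ for $j\ne k$
and
\[
M'(e_k)=M(-e_k+[-b^k]_+)+M(-e_k+[b^k]_+).
\]
So $M'$ is the mutation of $M$ defined in \cite{BZ,GY2}. The definition of
the $w_j'$ and \eqref{E} give $w_j'=t_j^{-1}M'((b')^j)$ for all $j\in\ex$.
The $t_j$ are unchanged, so the argument can be iterated.
\end{proof}

\section{Optimized frozen indices}\label{sopt}

This section concerns only integer matrices $\Bt$ which satisfy (S2) for
fixed numbers $d_k$. For a finite sequence $\bt$ in $\ex$, let
$\Bt(\bt)=(b_{ik}(\bt))$ be the result of mutating along $\bt$.

\begin{definition}
Let $u$ be frozen. A sequence $\bt$ is \emph{$(u,\ep)$-optimal} if
$\ep b_{uk}(\bt)\le0$ for all $k\in\ex$. The matrix $\Bt$ is
\emph{optimizable} if such a sequence exists for every frozen $u$ and both
signs $\ep$.
\end{definition}

\subsection{Persistence of a sign}
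The next lemma is related to standard properties of $g$-vectors. We derive
it directly from the commutative Laurent phenomenon, in the form which says
that frozen variables occur in cluster variables only with nonnegative
powers \cite[Proposition 11.2]{FZ}.

\begin{lemma}\label{lsign}
Let $u\in\ex$, let $v$ be frozen, and suppose that $\ep b_{iu}\ge0$ for all
$i\in\ex\cup\{v\}$. Then $\ep b_{vu}(\bt)\ge0$ for every sequence $\bt$ in
$\ex\setminus\{u\}$.
\end{lemma}

\begin{proof}
Replacing $\Bt$ with $\ep\Bt$, assume that $\ep=+$. Keep only the rows in
$\ex\cup\{v\}$, and add a frozen row with entry $-1$ in column $u$ and zeros
elsewhere. This row does not change along $\bt$. Take a commutative seed for
this matrix, with variables $X_i$ and a variable $Y$ for the new row. Its
mutation at $u$ produces $X_u'=(Y+C)/X_u$, where $C=\prod_iX_i^{b_{iu}}$.

The exchange relations along $\bt$ do not involve $Y$, and they treat $X_u$
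and $X_v$ as frozen. So $C$ is a Laurent polynomial in the variables
$X_i(\bt)$ which is polynomial in $X_u$ and $X_v$. Let $C_0$ be its value at
$X_u=0$.

The element $X_u'$ is Laurent in the seeds at $\bt$ and at $(\bt,u)$. Hence
its coefficient of $X_u^{-1}$ in the former seed, which is $Y+C_0$, is
divisible in the Laurent polynomial ring by
$Y+\prod_iX_i(\bt)^{b_{iu}(\bt)}$. Since $C_0$ does not involve $Y$, we get
$C_0=\prod_iX_i(\bt)^{b_{iu}(\bt)}$. Therefore $b_{vu}(\bt)\ge0$.
\end{proof}

\subsection{Invariants of pairs of frozen indices}
For distinct frozen indices $u,v$, define $\ga_{vu}(\varnothing)=0$ and
\[
\ga_{vu}(\bt,k)=\ga_{vu}(\bt)+
\frac{[b_{vk}(\bt)]_+[-b_{uk}(\bt)]_+-[-b_{vk}(\bt)]_+[b_{uk}(\bt)]_+}{d_k}.
\]
Clearly $\ga_{uv}=-\ga_{vu}$. Suppose that we choose $d_u>0$ and adjoin a
column $u$ with $b_{uu}=0$ and $b_{ku}=-(d_u/d_k)b_{uk}$ for $k\in\ex$. By
\eqref{mut}, for all sequences $\bt$ in $\ex$,
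\begin{equation}\label{corner}
b_{vu}(\bt)=b_{vu}+d_u\ga_{vu}(\bt).
\end{equation}

\begin{lemma}\label{lmin}
The function $\ep\ga_{vu}$ attains its minimum at every $(u,\ep)$-optimal
sequence.
\end{lemma}

\begin{proof}
Let $\bt$ be such a sequence. Adjoin a column as above, with $d_u$ an
integer multiple of every $d_k$, and with frozen entries which vanish at
$\bt$. Lemma \ref{lsign}, applied to the enlarged matrix at $\bt$, gives
$\ep b_{vu}(\bt')\ge0=\ep b_{vu}(\bt)$ for all $\bt'$. Now use
\eqref{corner}.
\end{proof}

For optimizable $\Bt$ we can therefore set
\begin{equation}\label{alpha}
\al^\ep_{vu}=-\min_\bt\ \ep\ga_{vu}(\bt),\qquad\text{and then}\qquad
\al^\ep_{vu}=\al^{-\ep}_{uv}.
\end{equation}

\subsection{Unfreezing an index}
Let $\Bt$ be optimizable, with rows $[1,N-1]$. Fix a frozen index $u$, a
sign $\ep$, and integers $a_v\ge0$ for the frozen $v\ne u$. Fix also a
positive rational number $d_u$ such that all $(d_u/d_k)b_{uk}$ are integers.
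Let $\wh B$ be obtained from $\Bt$ by adding a zero row $N$, and then a
column $u$ with entries
\begin{equation}\label{column}
b_{ku}=-\frac{d_u}{d_k}b_{uk},\qquad b_{uu}=0,\qquad
b_{vu}=\ep(a_v+d_u\al_{vu}^\ep),\qquad b_{Nu}=-\ep .
\end{equation}
Here and in the next proposition, $k$ runs over the exchangeable set $\ex$
of $\Bt$, while $v,v'$ denote distinct frozen indices of $\Bt$ other than
$u$.

\begin{proposition}\label{popt}
{\rm(a)} The matrix $\wh B$ is integral. At each $(u,\ep)$-optimal sequence
for $\Bt$, its $u$-th column is $\ep(g-e_N)$, where
$g\in\Zset_{\ge0}^{N-1}$, $g_u=0$, and $g_v=a_v$.

{\rm(b)} The matrix $\wh B$ is optimizable, and its invariants are
\[
\wh\al^{\pm}_{v'v}=\al^{\pm}_{v'v},\qquad
\wh\al^{\ep}_{vN}=0,\qquad
\wh\al^{-\ep}_{vN}=\al^+_{vu}+\al^-_{vu}+a_v/d_u .
\]
\end{proposition}

\begin{proof}
Negating the matrices interchanges the two signs, so assume that $\ep=+$.
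Let $\bt_\pm$ be $(u,\pm)$-optimal for $\Bt$. Row $N$ does not change under
mutations in $\ex$.

(a) By \eqref{corner} and Lemma \ref{lmin}, $b_{vu}(\bt_+)=a_v$. The entries
$b_{ku}(\bt_+)=-(d_u/d_k)b_{uk}(\bt_+)$ are nonnegative. They are integers
because the principal part of $\wh B$ is integral. Thus $\wh B(\bt_+)$ is
integral, and so is $\wh B$.

(b) We exhibit the four kinds of optimal sequences, and use Lemma \ref{lmin}
to compute the invariants.

\emph{The pair $(v,-)$.} By (a) and Lemma \ref{lsign}, $b_{vu}(\bt)\ge0$ for
all sequences $\bt$ in $\ex$. So a $(v,-)$-optimal sequence for $\Bt$ is
also one for $\wh B$. This gives $\wh\al^-_{v'v}=\al^-_{v'v}$, and the other
sign follows from \eqref{alpha}.

\emph{The pair $(v,+)$.} In $\wh B(\bt_+)$, row $u$ is nonpositive and
column $u$ is nonnegative outside row $N$. Hence mutation at $u$ does not
change the submatrix with rows $\ex\cup\{v\}$ and columns $\ex$, and it
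makes column $u$ nonpositive in these rows. Choose $\bt'$ in $\ex$ such that
$(\bt_+,\bt')$ is $(v,+)$-optimal for $\Bt$. At $(\bt_+,u,\bt')$, the
entries $b_{vk}$ are nonpositive by this choice, and $b_{vu}$ is nonpositive
by Lemma \ref{lsign}.

\emph{The pair $(N,+)$.} The empty sequence is optimal, so
$\wh\al^+_{vN}=0$.

\emph{The pair $(N,-)$.} In $\wh B(\bt_-)$, row $u$ is nonnegative. So
mutation at $u$ changes $b_{Nu}$ to $1$ and leaves the rest of row $N$ zero.
Thus $(\bt_-,u)$ is optimal. Only its last step contributes to $\ga_{vN}$,
and
\[
\wh\al^-_{vN}=b_{vu}(\bt_-)/d_u=a_v/d_u+\al^+_{vu}+\ga_{vu}(\bt_-)
=a_v/d_u+\al^+_{vu}+\al^-_{vu}.\qedhere
\]
\end{proof}

\section{From seeds of $B$ to seeds of $B[x;\sig,\de]$}\label{sstep}

\subsection{General assumptions}\label{sgen}
Fix a group homomorphism $\omega:\KK^*\to\Qset$. Call a seed
\emph{positive} if $\omega(q_k)>0$ for all $k\in\ex$. By \eqref{compat},
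positivity and (S1) imply (S2) with $d_k=\omega(q_k)$, and we always use
these $d_k$. In this section, $\Sigma$ is a positive seed with cluster
$(z_1,\dots,z_{N-1})$, and $B=\UU(\Sigma)$.

A seed $\wh\Sigma$ in a larger division algebra \emph{extends} $\Sigma$ if
its cluster is $(z_1,\dots,z_{N-1},y)$, its exchangeable set contains $\ex$,
and it has the same $w_k$ for $k\in\ex$. Then $\mu_k\wh\Sigma$ extends
$\mu_k\Sigma$ for $k\in\ex$, with the same $y$. In particular,
\begin{equation}\label{hat}
\wh\TT=\bigoplus_{m\in\Zset}\TT y^m,\qquad
\wh\TT_k=\bigoplus_{m\in\Zset}\TT_ky^m\quad(k\in\ex).
\end{equation}

For example, let $\sig$ be a symmetry of $\Sigma$. Adjoining the generator
$x$ of $B[x;\sig]$ as a frozen variable gives a seed $\wh\Sigma$ whose
exchange matrix has an extra zero row. By \eqref{hat},
$\UU(\wh\Sigma)=B[x;\sig]$.

\subsection{Skew derivations from cluster monomials}

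\begin{proposition}\label{pbuild}
Let $u$ be frozen, let $\la\in\KK^*$ have $\omega(\la)\ne0$, and let $\ep$
be the sign of $\omega(\la)$. Let $c$ be a monomial whose exponent
$g\in\Zset_{\ge0}^{N-1}$ satisfies $g_u=0$ and
\begin{equation}\label{g}
q_k^{g_k}\la^{b_{uk}}=1,\qquad\forall k\in\ex.
\end{equation}
Put $d=z_u^{-1}c$, and define
\begin{equation}\label{sigdel}
\sig(z^f)=\la^{-f_u}dz^fd^{-1},\qquad\de(b)=db-\sig(b)d .
\end{equation}

{\rm(a)} The map $\sig$ is a symmetry of $\Sigma$, and $\de$ restricts to a
locally nilpotent $\sig$-derivation of $B$. Moreover, $\sig(d)=\la d$,
$\de(z_u)\sim c$, and $\de(z_j)=0$ for $j\ne u$.

{\rm(b)} In $R=B[x;\sig,\de]$ put $y=z_ux-c$. Then $\Sigma$ extends to a
positive seed $\wh\Sigma$ with last variable $y$, exchangeable set
$\ex\cup\{u\}$, and
\[
w_u=(y^{-1}c)^\ep,\qquad q_u=\la^\ep .
\]
Mutation at $u$ replaces $z_u$ with $x$, and $R=\UU(\wh\Sigma)$.
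\end{proposition}

\begin{proof}
(a) We have $dw_kd^{-1}=q_k^{-g_k}w_k$, so \eqref{g} says that $\sig$ fixes
$w_k$. Clearly $\sig(d)=\la d$ and
\[
\de(z^f)=(1-\la^{-f_u})\,dz^f .
\]
So $\de$ preserves $S=\bigoplus_{m\ge0}\TT^{(u)}z_u^m$, and it is locally
nilpotent on $S$ because it lowers the $z_u$-degree.

Conjugation by $z_u$ is a symmetry, so $z_u$ is normal in $B$. The algebra
$B[z_u^{-1}]$ is defined by the same conditions as $\UU(\Sigma)$, with the
one on $\nu_u$ omitted. It contains $d$ and is therefore $\de$-stable. Since
$B=B[z_u^{-1}]\cap S$, part (a) follows.

(b) Put $t=x-d$. Then $tb=\sig(b)t$ for all $b\in\TT$, and $y=z_ut$. Hence
$(z_1,\dots,z_{N-1},y)$ is a cluster, and $y$ commutes with the $w_k$,
$k\in\ex$. The monomial $w=y^{-1}c=t^{-1}d$ satisfies
\[
wz^fw^{-1}=\la^{f_u}z^f,\qquad wtw^{-1}=\la^{-1}t,
\]
so it commutes with $y$. This proves (S1), and positivity is clear. The
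exponent of $w_u$ is $\ep(g-e_N)$, so $z_u'\sim z_u^{-1}(y+c)=x$.

We write $\UU(\wh\Sigma)$ as the intersection of two algebras. The first is
given by all the defining conditions except membership in $\wh\TT_u$. By
\eqref{hat}, it equals
\[
\bigoplus_{m\ge0}B[z_u^{-1}]\,y^m=\bigoplus_{m\ge0}B[z_u^{-1}]\,x^m .
\]
The second consists of the elements of $\wh\TT\cap\wh\TT_u$ with
$\nu_N\ge0$. By \eqref{V}, such an element is a sum of terms $az_u^m$ and
$ax^m$ with $a\in\TT^{(u)}[y^{\pm1}]$. These terms have distinct
$z_u$-degrees in $\wh\TT$, and $\nu_N(z_u)=\nu_N(x)=0$. Hence every
coefficient $a$ is polynomial in $y=z_ux-c$. So the second algebra is
generated by $S$ and $x$, and it equals $\bigoplus_{m\ge0}Sx^m$. The
intersection of the two is $\bigoplus_{m\geq0} Bx^m=R$.
\end{proof}

\subsection{Rigidity of the skew derivations of CGL extensions}\label{sfacts}
For a CGL extension $R$, we use the following results from
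\cite[Theorems 3.6 and 4.3, Proposition 4.7]{GY1}. The elements $y_j$ with
$j\le k<s(j)$ are the homogeneous primes of $R_k$, up to scalars. We have
$p(k)=-\infty$ exactly when $\de_k=0$. If $\de_k\ne0$, then
$c_k\notin y_{p(k)}R_{k-1}$, the element $y_{p(k)}^{-1}c_k$ has the same
$\HH$-eigenvalue as $x_k$, and
\begin{equation}\label{inner}
\de_k(b)=y_{p(k)}^{-1}c_k\,b-\sig_k(b)\,y_{p(k)}^{-1}c_k,
\qquad\forall b\in R_{k-1}.
\end{equation}

We also need the fact that the central $\HH$-invariant elements of
$\Fract(R_k)$ are scalars \cite[Theorem II.6.4]{BG}. Here is a proof which
will carry over to Poisson algebras. Put $t=x_k-y_{p(k)}^{-1}c_k$, or
$t=x_k$ if $\de_k=0$. Expand such an element as a Laurent series
$\sum a_mt^m$ over $\Fract(R_{k-1})$. Commutation with $t$ gives
$\sig_k(a_m)=a_m$, and invariance under $h_k$ then gives $\la_k^ma_m=a_m$.
So the element lies in $\Fract(R_{k-1})$, and induction applies.

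\begin{proposition}\label{prigid}
Let $R$ be a CGL extension of length $N$ with $\de_N\ne0$ and
$\omega(\la_N)\ne0$. Let $\ep$ be the sign of $\omega(\la_N)$. Suppose that
$R_{N-1}=B=\UU(\Sigma)$, that $\HH$ acts by symmetries of $\Sigma$, and that
$y_{p(N)}=z_u$ for a frozen index $u$ with
\[
\ep b_{uk}\le0,\qquad\forall k\in\ex .
\]
Then $c=c_N$ and $\la=\la_N$ satisfy the hypotheses of Proposition
{\rm\ref{pbuild}}, and $\sig=\sig_N$ and $\de=\de_N$ are given by
\eqref{sigdel}.
\end{proposition}

\begin{proof}
Grade $\TT$ by the $z_u$-degree. By \eqref{div}, $\nu_u(c)=0$. So the lowest
component $d_0$ of $d=z_u^{-1}c$ has degree $-1$.

\emph{Step 1: $d_0$ is a monomial.} For $j\ne u$, the element
$\de(z_j)\in B$ has no component of degree $-1$. Thus $d_0z_j=\sig(z_j)d_0$
by \eqref{inner}. Since $\sig(z_j)\sim z_j$, every monomial term $m$ of
$d_0$ satisfies the same equations. Also, $m$ has the same $\HH$-eigenvalue
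as $x_N$, so $\sig(m)=\la m$.

The automorphism $a\mapsto m^{-1}\sig(a)m$ rescales $z_u$, fixes the other
$z_j$, and multiplies $m$ by $\la$. As $m$ has degree $-1$, it multiplies
$z_u$ by $\la^{-1}$. Hence
\begin{equation}\label{sigm}
\sig(z^f)=\la^{-f_u}mz^fm^{-1},\qquad\forall f .
\end{equation}
The ratio of two terms of $d_0$ is therefore central in $\Fract(B)$ and
$\HH$-invariant, so it is a scalar. Thus $d_0$ is a monomial.

\emph{Step 2: $z_ud_0$ is a cluster monomial.} Let $g$ be its exponent. Then
$g_u=0$, and $g_v\ge0$ for the other frozen $v$ because $z_ud_0$ is a term
of $c\in B$. Since $\sig(w_k)=w_k$, equation \eqref{sigm} gives \eqref{g}.
Applying $\omega$, we find
\[
\omega(q_k)\,g_k=-\omega(\la)\,b_{uk}\ge0,\qquad\forall k\in\ex .
\]
So $g\ge0$, and $z_ud_0\in B$.

\emph{Step 3: $d=d_0$.} By Step 2 and \eqref{div}, the element
$b=d-d_0=z_u^{-1}(c-z_ud_0)$ lies in $B$. Suppose that $b\ne0$. Then $b$ and
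$d$ have the same highest component $e$, and $\sig(e)=\la e$. By
\eqref{inner} and induction, the highest component of $\de^r(b)$ is
\[
(1-\la)(1-\la^2)\cdots(1-\la^r)\,e^{r+1}\ne0
\]
for all $r$. This contradicts local nilpotence. Hence $d=d_0$, and
\eqref{sigdel} follows from \eqref{sigm} and \eqref{inner}.
\end{proof}

For the cluster $(y_1,\dots,y_{N-1})$, the Poisson counterpart of Step 1 was
proved by Liu, Lu, and Mi \cite{LLM}. Step 3 is a graded variant of the
argument for \cite[Lemma 3.3]{GY1}.

\section{Cluster structures and classification of CGL extensions}
\label{smain}

\subsection{Data and their exchange matrices}\label{sdata}
Let $\eta$ be a function on $[1,N]$. We call its values \emph{colors}; only
its level sets matter. Thus $p(k)$ and $s(k)$ are the previous and the next
index with the color of $k$, or $-\infty$ and $+\infty$ if there are none.
Put
\[
D=\{k\mid p(k)=-\infty\},\qquad D'=[1,N]\setminus D,\qquad
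P_k=\{v\mid v<k<s(v)\}.
\]
The set $P_k$ has one element of each color which occurs before $k$, other
than $\eta(k)$.

\begin{definition}
A \emph{datum} of length $N$ consists of such a function $\eta$ and
\begin{enumerate}
\item[(1)] non-roots of unity $\la_k\in\KK^*$ for $k\in D'$;
\item[(2)] integers $a_{kv}\ge0$ for $k\in D'$ and $v\in P_k$;
\item[(3)] scalars $\la_{kj}\in\KK^*$ for $j<k$ in $D$.
\end{enumerate}
In the datum of a CGL extension, $\eta$, $\la_k$, $\la_{kj}$ are as in the
introduction, and $a_{kv}$ is the largest $a$ such that
$c_k\in y_v^aR_{k-1}$.
\end{definition}

The datum of a CGL extension is unchanged when the generators are rescaled.
It is also independent of the torus. Indeed, $\la_k$ is determined by
$\sig_k\de_k=\la_k\de_k\sig_k$. If $\HH$ and $\HH'$ both satisfy (i)--(iii),
then so does $\HH\times\HH'$. For all three tori, $R_k$ has
$|\{j\le k\mid\de_j=0\}|$ homogeneous primes up to scalars, so these primes
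are the same.

Given a datum, choose $\omega:\KK^*\to\Qset$ with $\omega(\la_k)\ne0$ for
all $k\in D'$. This is possible because the $\la_k$ are finitely many
nonzero vectors in $\KK^*\otimes\Qset$. Write $\omega(\la_k)=\ep_k\ell_k$
with $\ep_k=\pm1$ and $\ell_k>0$. Put $\ex=p(D')$ and
\[
q_{p(k)}=\la_k^{\ep_k},\qquad d_{p(k)}=\ell_k\qquad(k\in D').
\]

Fix $k\in D'$ and $v\in P_k$. Let $L$ be the set of indices $l<k$ in $D'$
which have one of the two colors $\eta(k),\eta(v)$. For $l\in L$, put
$a_l^*=a_{lj}$ if $P_l$ has an element $j$ of the other one of these two
colors, and $a_l^*=0$ if it does not. Put $\tau_l=\ep_l$ if
$\eta(l)=\eta(k)$, and $\tau_l=-\ep_l$ if $\eta(l)=\eta(v)$. Define
\[
r_{kv}=\begin{cases}
a_{kv}+\ell_k\sum_{l\in L}a_l^*/\ell_l,&
\text{if }L\ne\varnothing\text{ and }\tau_{\max L}=-\ep_k,\\
a_{kv},&\text{otherwise.}\end{cases}
\]
The \emph{matrix of the datum} has the following column $u=p(k)$ for each
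$k\in D'$:
\begin{equation}\label{matrix}
b_{ju}=\begin{cases}
-\ep_k,& j=k,\\
\ep_kr_{kj},& j\in P_k,\\
-(d_u/d_j)\,b_{uj},& s(j)<k,\\
0,& j=u\text{ or }j>k.\end{cases}
\end{equation}
The entry $b_{uj}$ in the third line is given by one of the other three
lines.

\begin{definition}
A datum is \emph{admissible} if its matrix has integer entries and
$q_k^{b_{kj}}q_j^{b_{jk}}=1$ for all $j,k\in\ex$.
\end{definition}

We prove Theorem \ref{tB} for each choice of $\omega$, so admissibility does
not depend on this choice.

\subsection{Proof of Theorem \ref{tA}}
Choose $\omega$ for the datum of $R$. We construct the seed
$\Sigma=\Sigma(R)$ by induction on $N$, with three additional properties: it
is positive, $\HH$ acts by symmetries of it, and its exchange matrix is
optimizable. For $N=0$ we take the empty seed. Let $N>0$ and $B=R_{N-1}$.

If $\de_N=0$, adjoin $y_N=x_N$ to $\Sigma(B)$ as in Subsection \ref{sgen}.
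This gives a seed with $\UU(\Sigma(R))=R$ and the three properties. The new
row is zero, so the invariants $\al$ which involve it vanish, and the others
do not change.

Suppose that $\de_N\ne0$, and put $u=p(N)$ and $\ep=\ep_N$. Choose a
$(u,\ep)$-optimal sequence $\bt$, in a way which depends only on $u$, $\ep$,
and the exchange matrix of $\Sigma(B)$. Let $\Sigma'$ be the mutation of
$\Sigma(B)$ along $\bt$. By Proposition \ref{pLaurent}, $B=\UU(\Sigma')$.
Propositions \ref{prigid} and \ref{pbuild} show that $c_N$ is a cluster
monomial of $\Sigma'$. They also give a positive seed $\wh\Sigma$ which
extends $\Sigma'$, has last variable $y_N$, and satisfies
$\UU(\wh\Sigma)=R$. The torus $\HH$ acts by symmetries of $\wh\Sigma$,
because $y_N$ and $c_N$ have the same eigenvalue.

Define $\Sigma(R)$ by mutating $\wh\Sigma$ along the reverse of $\bt$. It
extends $\Sigma(B)$, so its cluster is $(y_1,\dots,y_N)$. Column $u$ of the
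exchange matrix of $\wh\Sigma$ is $\ep(g-e_N)$, where $g$ is the exponent of
$c_N$. By \eqref{div}, $g_v=a_{Nv}$ for $v\in P_N$, and the other entries of
$g$ are determined by (S2). Proposition \ref{popt}(a) therefore identifies
the exchange matrix of $\Sigma(R)$ with the matrix $\wh B$ of
\eqref{column}, for $a_v=a_{Nv}$ and $d_u=\ell_N$. It is optimizable by
Proposition \ref{popt}(b).

In both cases, every cluster of $B$ is part of a cluster of $R$, and $x_N$
is a cluster variable. So all $x_k$ are cluster variables, all $c_k$ are
cluster monomials, and
\[
R\subseteq\calA(\Sigma(R))\subseteq\UU(\Sigma(R))=R .
\]

It remains to derive \eqref{matrix}. Fix $k\in D'$ and $v\in P_k$. At each
stage of the induction, every color which has appeared has exactly one
frozen index. Let $u'$ and $v'$ be the current frozen indices of the colors
$\eta(k)$ and $\eta(v)$, and follow the pair
$(\al^+_{v'u'},\al^-_{v'u'})$. It is $(0,0)$ when the second of the two
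colors first appears. By Proposition \ref{popt}(b) and \eqref{alpha}, steps
of other colors leave it unchanged. At a later step $l\in L$, its sum grows
by $a_l^*/\ell_l$ and its entry with sign $\tau_l$ becomes $0$. Just before
step $k$ we thus have $a_{kv}+\ell_k\al^{\ep_k}_{v,p(k)}=r_{kv}$, and
\eqref{column} becomes \eqref{matrix}. \qed

\medskip
The last nonzero entry of $b^{p(k)}$ is $\pm1$, in row $k$. Hence
\begin{equation}\label{basis}
\{b^j\mid j\in\ex\}\cup\{e_j\mid j\in D\}\ \text{ is a basis of }\Zset^N .
\end{equation}
Suppose that (A) holds, and let $G$ be the group appearing there. Squaring
is injective on $G$, and the commutation scalars of the $y_j$ are products
of the $\la_{kj}^{\pm1}$ \cite[Theorem 1.2(b)]{GY1}. So $\Omega$ has a
unique $G$-valued square root $\rho$, and it satisfies the hypotheses of
Proposition \ref{pframe}. This proves the assertion made after Theorem
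\ref{tA}.

\subsection{Proof of Theorem \ref{tB}}
The datum of a CGL extension is admissible by the preceding proof and
\eqref{compat}. By \eqref{basis}, the symmetries of $\Sigma(R)$ form a
torus, and a symmetry is specified by arbitrary eigenvalues on the elements
$y_j=x_j$, $j\in D$.

\emph{Injectivity.} Let $R$ and $R'$ have the same datum. We show by
induction that there is an isomorphism between them which matches the
generators up to scalars and matches $\Sigma(R)$ with $\Sigma(R')$. So
identify $R_{N-1}$ and $R'_{N-1}$ with one algebra $B$, carrying one seed
$\Sigma(B)$.

If $N\in D$, then $\sig_N$ and $\sig_N'$ are symmetries of $\Sigma(B)$ with
the same eigenvalues on the $x_j$, $j\in D\setminus\{N\}$. Hence they are
equal. If $N\in D'$, then $c_N$ and $c_N'$ are monomials in the seed
$\Sigma'$ with the same exponent, say $c_N'=\xi c_N$. By \eqref{sigdel},
$\sig_N'=\sig_N$ and $\de_N'=\xi\de_N$. So $x_N'\mapsto\xi x_N$ defines an
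isomorphism. It sends $y_N'$ to $\xi y_N$ and preserves $w_u$, so it matches
the seeds.

\emph{Surjectivity.} The restriction of an admissible datum to $[1,N-1]$ is
admissible. By induction, it is the datum of a CGL extension $B$.

If $N\in D$, let $\sig$ be the symmetry of $\Sigma(B)$ with eigenvalues
$\la_{Nj}$, $j\in D\setminus\{N\}$. Put $R=B[x_N;\sig]$, with the seed
$\wh\Sigma$ of Subsection \ref{sgen}.

If $N\in D'$, put $u=p(N)$. The computation at the end of the proof of
Theorem \ref{tA} shows that the matrix of the datum is the matrix $\wh B$ of
\eqref{column}. Mutate along a $(u,\ep_N)$-optimal sequence, and let $g$ be
as in Proposition \ref{popt}(a). The relations \eqref{compat} are preserved
by \eqref{mut}, since they imply $q_i^{b_{ik}b_{kj}}=q_j^{b_{jk}b_{ki}}$.
For the pairs $(k,u)$ they now give \eqref{g} with $\la=\la_N$. So
Proposition \ref{pbuild}, applied to the mutated seed and $c=z^g$, yields an
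algebra $R=B[x_N;\sig,\de]$ and a seed $\wh\Sigma$.

In both cases, let $\HH$ be the group of symmetries of $\wh\Sigma$. It is a
torus, as in \eqref{basis}, and it acts rationally on $R=\UU(\wh\Sigma)$.
The $x_k$ are eigenvectors, being cluster variables. Every symmetry of
$\Sigma(B)$ extends to an element of $\HH$: the eigenvalue of the last
variable is arbitrary if $N\in D$, and is that of $c$ if $N\in D'$. In
particular, $h_1,\dots,h_{N-1}$ and $\sig$ extend. If $N\in D$, choose the
extension $h_N$ of $\sig$ to multiply $x_N$ by a non-root of unity. If
$N\in D'$, it multiplies $x_N$ by $\la_N$, because $\sig(d)=\la_Nd$. Thus
$R$ is a CGL extension.

For $N\in D$, it clearly has the given datum. Let $N\in D'$. By the proof of
Theorem \ref{tA} and Proposition \ref{pbuild}(a), the predecessor of $N$ in
$R$ labels the only frozen variable of $B$ which $\de$ does not kill, and
$\de$ sends this variable to a multiple of $c_N$. So the predecessor is $u$
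and $c_N\sim c$. By \eqref{div}, $R$ has the given datum. \qed

\subsection{Examples}

\begin{example}
If $\la_k\in\{q,q^{-1}\}$ for all $k\in D'$, with $q$ not a root of unity,
then every datum is admissible. So the colors, the signs, the integers
$a_{kv}$, and the scalars in (3) can all be chosen freely.
\end{example}

\begin{example}
If there is only one color, all $P_k$ are empty. Admissibility then says
that $\la_{k+1}$ is an integer power of $\la_k$ for $2\le k<N$. So the CGL
extensions of rank one and length $N\ge2$ are parametrized by a non-root of
unity and $N-2$ nonzero integers.

The nonsymmetric algebra of \cite[Example 4.4]{GY1} has $\la_2=q^{-1}$ and
$\la_3=q^{r+1}$. For $\omega(q)=1$, its exchange matrix has columns
$(0,1,0)$ and $(-r-1,0,-1)$. Mutating at $1$ and then at $2$ gives the
exchange relations
\[
x_1x_2=y_2+(1-q)^{-1},\qquad y_2x_3=y_3+(q^{r+1}-1)^{-1}x_2^{r+1}.
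\]
\end{example}

\begin{example}\label{esign}
Let $\operatorname{char}\KK\ne2$. Take the colors $(1,2,1,2)$, with
$\la_3=q$, $\la_4=-q$, $a_{32}=2$, $a_{43}=0$, and $\omega(q)=1$. The
columns are $b^1=(0,2,-1,0)$ and $b^2=(-2,0,2,-1)$, so the datum is
admissible. A bicharacter $\rho$ as in Proposition \ref{pframe} would give
\[
1=\rho(b^1,b^2)\rho(b^2,b^1)=t_1^{-2}t_2^2=q_1^{-1}q_2=-1 .
\]
So this seed has no compatible toric frame over any extension of $\KK$.
\end{example}

\section{The Cauchon quantum torus}\label{sCauchon}

Let $R=B[x;\sig,\de]$ be a CGL extension, with $B=R_{N-1}$, $x=x_N$, and
$\la=\la_N$. The first step of Cauchon's procedure \cite{Ca}, see also
\cite[\S6.1]{GY1}, applies the algebra embedding
\[
\theta:B\to R[x^{-1}],\qquad
\theta(b)=\sum_{m\ge0}\frac{(1-\la)^{-m}}{[m]_\la!}\,
\de^m\sig^{-m}(b)\,x^{-m},
\]
to $x_1,\dots,x_{N-1}$. The remaining steps carry out the procedure for $B$
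inside $\Fract\theta(B)$ and leave $x$ unchanged. Extend $\theta$ to
$\Fract(B)$. Then the Cauchon torus of $R$ is generated by $x^{\pm1}$ and
the image under $\theta$ of the Cauchon torus of $B$.

\begin{proof}[Proof of Theorem \ref{tC}]
Let $\ex$ be the exchangeable set of $B$. Say that a seed $\Sigma''$ of $R$
\emph{lies over} a seed $\Sigma'$ of $B$ if $x$ is a variable of $\Sigma''$
with index outside $\ex$, the torus $\TT''$ is generated by $\theta(\TT')$
and $x^{\pm1}$, and $w_k''=\theta(w_k')$, $q_k''=q_k'$ for $k\in\ex$.

In this situation $\theta$ takes monomials to monomials, since these are the
units of the tori. By \eqref{phi}, it intertwines the automorphisms
$\phi_k^\pm$ of the two seeds for $k\in\ex$, and those of $\Sigma''$ fix
$x$. The entries $b_{kj}$ with $j,k\in\ex$ agree, because they are
determined by the commutation of $w_k$ with $w_j$. Hence $\mu_k\Sigma''$
lies over $\mu_k\Sigma'$ for $k\in\ex$. By induction, the Cauchon torus of
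$B$ is the torus of a seed. So it suffices to find one pair
$\Sigma'',\Sigma'$ as above.

If $\de=0$, then $\theta$ is the inclusion and $\Sigma(R)$ lies over
$\Sigma(B)$. Otherwise, take $\Sigma'$, $\wh\Sigma$, $u$, $\ep$ from the
proof of Theorem \ref{tA}, and write $y=y_N$, $c=c_N$. By \eqref{sigdel},
$\de\sig^{-1}(z_u)=(\la-1)c$, while $\de$ kills $c$ and the $z_j$ with
$j\ne u$. So $\theta$ fixes these $z_j$, and
$\theta(z_u)=z_u-cx^{-1}=yx^{-1}$. Since $y$ commutes with $c$,
\[
\theta(z_u^{-1})=xy^{-1}=z_u^{-1}(1+y^{-1}c)=\phi_u^\ep(z_u^{-1}).
\]
Thus $\theta$ is the restriction of $\phi_u^\ep$ to $\Fract(B)$. As
$\ep b_{uk}\le0$ for all $k\in\ex$, the seed $\mu_u\wh\Sigma$ lies over
$\Sigma'$.
\end{proof}

\section{Poisson CGL extensions}\label{sPoisson}

\subsection{Setting}
Let $\operatorname{char}\KK=0$. A \emph{Poisson CGL extension} is a
polynomial Poisson algebra $R=\KK[x_1,\dots,x_N]$ with a rational Poisson
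action of a torus $\HH$, such that the $x_k$ are eigenvectors and
\[
\{x_k,b\}=\sig_k(b)x_k+\de_k(b),\qquad\forall b\in R_{k-1}.
\]
Here $\de_k$ is a locally nilpotent derivation of $R_{k-1}$, and $\sig_k$ is
the action of some $h_k\in\operatorname{Lie}\HH$ whose eigenvalue $\la_k$ on
$x_k$ is nonzero.

By \cite[Theorem 5.5]{GY3}, there are elements $y_k$ of the form \eqref{y}
such that the $y_j$ with $j\le k<s(j)$ are, up to scalars, the homogeneous
prime elements of $R_k$ which generate Poisson ideals. Let $\de_k\ne0$ and
$d=y_{p(k)}^{-1}c_k$. Then $x_k-d$ divides $\{x_k-d,b\}$ in
$\Fract(R_{k-1})[x_k]$, which gives the analog of \eqref{inner}:
\begin{equation}\label{Pinner}
\de_k(b)=\{d,b\}-\sig_k(b)d,\qquad\forall b\in R_{k-1}.
\end{equation}

Data are defined as in Subsection \ref{sdata}, with the additive group of
$\KK$ in place of $\KK^*$. Thus $\la_k\ne0$, $\la_{kj}\in\KK$, the map
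$\omega:\KK\to\Qset$ is additive, and $q_{p(k)}=\ep_k\la_k$. A datum is
admissible if the matrix \eqref{matrix} is integral and
$q_kb_{kj}+q_jb_{jk}=0$ for all $j,k\in\ex$.

\subsection{Proof of Theorem \ref{tD}}
Section \ref{sopt} applies as it stands. We list the changes needed in the
other sections.

\emph{Seeds.} A cluster is now a log-canonical free generating set of a
Poisson field. Condition (S1) becomes $\{w_k,z_j\}=0$ for $j\ne k$ and
$\{w_k,z_k\}=q_kw_kz_k$ with $q_k\ne0$. The $\phi_k^\ep$ are Poisson
automorphisms, and mutation is defined as before, except that
$w_k'=w_k^{-1}$.

In Proposition \ref{pLaurent}, replace conjugation by $\Psi(w)$ with
$\exp\{\Lambda(w),-\}$, where $\Lambda\in X\KK[[X]]$ satisfies
$-\ep q_kX\Lambda'(X)=\log(1+X)$. This automorphism agrees with $\phi$ on
$\FF$. Both it and its inverse preserve $V$, because $\TT\cap\TT_j$ is a
graded Poisson algebra containing $w$. The computation in Proposition
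\ref{pframe}, with $\rho=1$ and $t_k=1$, shows that under \eqref{basis} a
rescaling gives $w_k=z^{b^k}$ in all seeds. These are then ordinary seeds of
geometric type.

\emph{Proposition \ref{pbuild}.} Condition \eqref{g} becomes
$q_kg_k+\la b_{uk}=0$. Put
\begin{equation}\label{Psig}
\sig(z^f)=d^{-1}\{d,z^f\}-\la f_uz^f,\qquad
\de=\{d,-\}-d\sig=\la c\,\partial/\partial z_u .
\end{equation}
The derivation $\sig$ has the $z_j$ as eigenvectors and kills the $w_k$, so
it preserves $B$. The derivation $\de$ preserves $S$ and the Poisson algebra
$B[z_u^{-1}]$, hence also $B$, and it is locally nilpotent on $B$. Extend
the bracket to $\Fract(B)[t]$ by $\{t,b\}=\sig(b)t$, and put $x=t+d$ and
$R=B[x]$. Then $\{x,b\}=\sig(b)x+\de(b)$. The element $w=d/t$ satisfies
$\{w,z^f\}=\la f_uwz^f$ and $\{w,t\}=-\la wt$, so it Poisson commutes with
$y=z_ut$. This gives (S1). The proof that $R=\UU(\wh\Sigma)$ is unchanged.

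\emph{Proposition \ref{prigid}.} The series argument of Subsection
\ref{sfacts} gives $\sig_k(a_m)=0$ and $m\la_ka_m=0$. So the invariant
Poisson central elements of $\Fract(R_k)$ are scalars. In Step 1, equation
\eqref{Pinner} gives $\{m,z_j\}=\sig(z_j)m$ for $j\ne u$ and each term $m$
of $d_0$. Together with $\sig(m)=\la m$, this yields the first formula of
\eqref{Psig} with $m$ in place of $d$. Hence $d_0$ is a monomial. Step 2 is
unchanged, using $\sig(w_k)=0$. In Step 3, the highest component of
$\de^r(b)$ is $r!\,(-\la)^re^{r+1}\ne0$.

The inductions of Section \ref{smain} use only these propositions, Section
\ref{sopt}, and the description of the elements $y_k$. They therefore apply,
with the $h_k$ taken in the Lie algebra of the torus of symmetries, and they
give both assertions of Theorem \ref{tD}. \qed

\begin{thebibliography}{99}

\bibitem{BFZ} A. Berenstein, S. Fomin, and A. Zelevinsky, \emph{Cluster
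algebras III: Upper bounds and double Bruhat cells}, Duke Math. J.
\textbf{126} (2005), 1--52.

\bibitem{BZ} A. Berenstein and A. Zelevinsky, \emph{Quantum cluster
algebras}, Adv. Math. \textbf{195} (2005), 405--455.

\bibitem{BG} K. A. Brown and K. R. Goodearl, \emph{Lectures on Algebraic
Quantum Groups}, Birkh\"auser, Basel, 2002.

\bibitem{Ca} G. Cauchon, \emph{Effacement des d\'erivations et spectres
premiers des alg\`ebres quantiques}, J. Algebra \textbf{260} (2003),
476--518.

\bibitem{Fei} J. Fei, \emph{Crystal structure of upper cluster algebras},
arXiv:2309.08326.

\bibitem{FG} V. V. Fock and A. B. Goncharov, \emph{Cluster ensembles,
quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{42} (2009), 865--930.

\bibitem{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras II: Finite
type classification}, Invent. Math. \textbf{154} (2003), 63--121.

\bibitem{GY1} K. R. Goodearl and M. T. Yakimov, \emph{From quantum Ore
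extensions to quantum tori via noncommutative UFDs}, Adv. Math.
\textbf{300} (2016), 672--716.

\bibitem{GY2} K. R. Goodearl and M. T. Yakimov, \emph{Quantum cluster
algebra structures on quantum nilpotent algebras}, Mem. Amer. Math. Soc.
\textbf{247} (2017); arXiv:1309.7869.

\bibitem{GY3} K. R. Goodearl and M. T. Yakimov, \emph{Cluster algebra
structures on Poisson nilpotent algebras}, Mem. Amer. Math. Soc.
\textbf{290} (2023); arXiv:1801.01963.

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, and M. Kontsevich,
\emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc.
\textbf{31} (2018), 497--608.

\bibitem{LLR} S. Launois, T. H. Lenagan, and L. Rigal, \emph{Quantum unique
factorisation domains}, J. London Math. Soc. (2) \textbf{74} (2006),
321--340.

\bibitem{LLM} Z. Liu, J.-H. Lu, and Y. Mi, \emph{Mutation matrices from
Poisson CGL extensions}, arXiv:2607.07028.

\bibitem{LM} J.-H. Lu and M. Matviichuk, \emph{Deformations of
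$T$-log-symplectic log-canonical Poisson structures and symmetric Poisson
CGL extensions}, arXiv:2503.05644.

\bibitem{Y} M. Yakimov, \emph{Maximal green sequences for quantum and
Poisson CGL extensions}, arXiv:2603.14376.

\end{thebibliography}
\end{document}
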